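# Nearly Optimal Polynomial-time Estimation for High-dimensional Mixtures of Spiked Gaussians

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article studies density estimation for mixtures of $k$ Gaussians in $\mathbb R^d$, where each covariance is an unknown multiple of the identity plus a positive semidefinite matrix of rank at most $r$. A procedure based on double projection & thresholding, MixDPT, is proposed. For fixed $k$ and $r$ it runs in polynomial time and returns a mixture of the same form. Its total variation error is $O((\eta+\sqrt{d/n})\log^2 n)$, where $\eta$ is the distance from the sampling distribution to the model. This is optimal up to the logarithm, and no condition is placed on the weights, means, variances or separation. Even for spherical mixtures, the best polynomial-time rate known in this generality was $(d/n)^{1/4}$. In Hellinger distance the conclusion is different: under a planted clique conjecture, the rate $(d/n)^{1/4}$ cannot be improved in polynomial time beyond logarithmic factors, and MixDPT attains it.

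## 1 Introduction

High-dimensional data often come from several subpopulations, each varying along a few directions of its own and observed with its own level of noise. The standard model for such data is the mixture of probabilistic principal component analyzers (Tipping and Bishop, 1999), in which every component is a Gaussian with a spiked covariance. Spherical Gaussian mixtures are the case with no spikes. For a fixed number of components and spikes the model has $O(d)$ parameters, so one expects $d/\epsilon^2$ observations to suffice for total variation error $\epsilon$.

For spherical mixtures this is true up to logarithms if exponential time is allowed (Ashtiani et al., 2020). Efficient methods have fallen short. Acharya et al. (2014) gave a polynomial-time estimator that uses $O_k(d\log^2 d/\epsilon^4)$ observations, and a lower bound of $\Omega_k(d/\epsilon^2)$. When a fraction $\eta$ of the data is corrupted, Diakonikolas et al. (2016) obtained error $\tilde O(\mathrm{poly}(k)\sqrt\eta)$ from polynomially many observations. Doss et al. (2023) asked whether the rate $\sqrt{d/n}$ is attainable efficiently when all covariances are the identity and the means lie in a ball of constant radius. He and Cheng (2026) recently answered this in the affirmative, in Hellinger distance. Another line of work improves the dependence of the running time on $k$ (Diakonikolas and Kane, 2020; Do and Dao, 2026).

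For spiked components, the assumption-free guarantees we know of come from algorithms for general Gaussian mixtures (Moitra and Valiant, 2010; Bakshi et al., 2022). Their sample size is a polynomial in $d$ whose degree grows with $k$. Liu and Moitra (2022) reach error $\tilde O(\eta)$ for general mixtures, with an improper estimator, polynomially many observations, and conditions on the weights and variances.

In this article we show that $\tilde O(d/\epsilon^2)$ observations suffice in polynomial time for all mixtures of a fixed number of Gaussians with a fixed number of spikes. There are three obstacles. First, principal component analysis misses signals of size $(d/n)^{1/4}$, and these can change the density by the same amount. Second, the moment characterizations used for bounded location mixtures deteriorate as the means grow, and they do not cover unknown scales. Third, one cannot go through the Hellinger distance, because the desired rate is computationally hard in that distance (Theorem 2).

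Our starting point is the *double projection & thresholding* scheme of Zhang and Han (2019) for sparse tensor SVD. A first, crude thresholding keeps only strong signals. What survives is used to learn a few right factors. All of the data are then projected on these factors, where weak signals can be recovered with a much lower threshold. In our problem the first round finds a subspace of dimension $O(k(r+1))$. The right factors are bounded functions of the data in that subspace, built from posterior means. After the second projection the missed signal enters linearly rather than quadratically.

The closest earlier work is He and Cheng (2026). They also recover the terms that are linear in the missed directions, by contracting Hermite moment tensors. We replace moments by bounded test functions and a convex program, which frees the analysis from the sizes of the parameters. We also borrow outlier filtering and reweighting from Diakonikolas et al. (2016), the encoding of a Gaussian by a few of its own samples from Ashtiani et al. (2020), and grid search followed by selection from Acharya et al. (2014).

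Section 2 gives the model, and Section 3 the procedure. Upper and lower bounds are stated in Section 4. Section 5 treats the choice of hyperparameters. The proofs are in Section 6, with technical lemmas in the Appendix.

## 2 Problem Formulation

### 2.1 Notations and Preliminaries

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. Total variation is $\mathrm{TV}(P,Q)=\frac12\int|p-q|$, and $H^2(P,Q)=\int(\sqrt p-\sqrt q)^2\le 2\,\mathrm{TV}(P,Q)$. The letters $C,c$ denote universal constants that may vary between lines.

For a subspace $V\subseteq\mathbb R^d$, let $\Pi_V$ and $\Pi_V^\perp$ be the projections on $V$ and $V^\perp$. We identify $V^\perp$ with $\mathbb R^m$, where $m=d-\dim V$, and define the normalized residual
$$u_V(X)=\sqrt m\,\Pi_V^\perp X/|\Pi_V^\perp X|.$$
If $\Pi_V^\perp X=0$, it is any fixed vector of norm $\sqrt m$. Running times refer to real arithmetic, with elementary functions, eigendecompositions and Gaussian sampling available.

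### 2.2 Spiked Mixture Model

For $k\ge1$ and $0\le r<d$, let $\mathcal G_{k,r}$ be the class of distributions
$$\sum_{i=1}^k w_i\,N(\mu_i,\ \sigma_i^2I_d+W_iW_i^\top),\qquad \mu_i\in\mathbb R^d,\quad W_i\in\mathbb R^{d\times r},\quad\sigma_i>0,$$
with arbitrary mixing weights $w_i\ge 0$. Put $K=k(r+1)$ and $F_i=[\mu_i,W_i]$. A draw from component $i$ is
$$X=F_i\zeta+\sigma_iZ,\qquad \zeta=(1,\xi^\top)^\top,\quad \xi\sim N(0,I_r),\quad Z\sim N(0,I_d).$$
Note that $\mathbb E\zeta\zeta^\top=I_{r+1}$.

We observe $4n$ independent draws from an arbitrary distribution $P$, split into four parts $S_0,\dots,S_3$ of size $n$. The misspecification $\eta=\inf_{P^*\in\mathcal G_{k,r}}\mathrm{TV}(P,P^*)$ is unknown. The goal is to find $\hat P\in\mathcal G_{k,r}$ close to $P$.

**Remark 1.** The sign of the spikes matters. If the covariances may be the identity *minus* a rank-one matrix, statistical query algorithms need $d^{\Omega(k)}$ resources (Diakonikolas, Kane and Stewart, 2017).

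## 3 The MixDPT Procedure

The procedure has hyperparameters $\varepsilon,\nu\in\{0,1/n,\dots,1\}$ with $\varepsilon>0$, and makes further discrete choices in Steps 1 and 3. All of these are selected in Section 5. Set
$$L=C_1\log n,\quad \delta=C_2L^{3/2}\varepsilon,\quad w_0=C_3(r+2)\delta,\quad \beta=C_4k(r+1)^5\delta,$$
$$\delta'=C_5L\beta,\qquad \lambda=C_6\sqrt{KL}\,\beta,$$
where $C_1,\dots,C_6$ are large constants chosen in this order. Let $h=n^{-C_7}$ for a large integer $C_7$. A *grid number* is an integer multiple of $h$ in $[-1/h,1/h]$.

**Step 1 (Initialization: seeds).** Choose $k'\le k$ tuples $(X_{i,0},\dots,X_{i,r+1})$ of points of $S_0$, and let $V_0$ be the span of all these points. Put $\mathbf X_i=[X_{i,0},\dots,X_{i,r}]$. Let $\ell_i$ be the distance from $X_{i,r+1}$ to the affine hull of the columns of $\mathbf X_i$. If $d<16K$, set $V=\mathbb R^d$ and omit Steps 2 and 4; the output is then the anchor of Step 3.

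**Step 2 (First projection & thresholding).** Let $u_t=u_{V_0}(X_t)$ for $X_t\in S_1$. For weights $\omega\in[0,1]^n$, write $\hat\Sigma(\omega)=n^{-1}\sum_t\omega_tu_tu_t^\top$. Run the following algorithm.

> **Algorithm 1.** Start from $\omega\equiv1$. While the $6K$-th largest eigenvalue of $\hat\Sigma(\omega)$ exceeds $\nu+10\delta$:
>
> 1. Let $U$ hold the top $6K$ eigenvectors, and let $\Lambda$ be the diagonal matrix of their eigenvalues minus $\nu$. Put $\tau_t=|\Lambda^{-1/2}U^\top u_t|^2$.
> 2. Order the points of positive weight by decreasing $\tau_t$. Let $J$ be the shortest initial segment of weight at least $2\varepsilon n$. Abort if there is none.
> 3. For $t\in J$, multiply $\omega_t$ by $1-\tau_t/\max_{s\in J}\tau_s$.
>
> Return $V$, the sum of $V_0$ and the span of the top $6K$ eigenvectors.

Each pass sets a weight to zero, so there are at most $n$ passes. Since $\dim V\le 8K$, both $V_0^\perp$ and $V^\perp$ have dimension at least $d/2\ge 8K$.

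**Step 3 (Anchor).** For each $i\le k'$, choose:

- a grid number $\tilde w_i\ge1/n$, with $\sum_i\tilde w_i=1$;
- a scale $\tilde\sigma_i$ equal to $\ell_i$ times a positive grid number;
- a matrix $A_i=(\Pi_V\mathbf X_i-\tilde\sigma_i\tilde{\mathbf Z}_i)\tilde\Xi_i^{-1}$.

Here the $r+1$ columns of $\tilde{\mathbf Z}_i$ lie in $V$ and have grid coordinates in a fixed orthonormal basis. The matrix $\tilde\Xi_i$ is invertible, with grid entries and first row $(1,\dots,1)$.

For $B=[B_1,\dots,B_k]\in\mathbb R^{m\times K}$, with $B_i=0$ for $i>k'$, let $P_B\in\mathcal G_{k,r}$ be the mixture with weights $\tilde w_i$, scales $\tilde\sigma_i$ and matrices $F_i=A_i+\tilde\sigma_iB_i$. Put $\rho(B)=\sum_i\tilde w_i\|B_i\|_F^2$. The *anchor* is $Q=P_0$.

**Step 4 (Second projection & thresholding).** Write $x=\Pi_VX$, $y=\Pi_V^\perp X$, $T=(x,|y|)$ and $u=u_V(X)$. For a draw from component $i$, let $\chi\in\mathbb R^K$ have $i$-th block $\zeta|y|/(\tilde\sigma_i\sqrt m)$ and all other blocks zero. Define
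$$\psi(T)=\mathbb E_Q[\chi\mid T].$$
This is explicit: its $i$-th block is the posterior probability of component $i$, times the Gaussian posterior mean of $\zeta$, times $|y|/(\tilde\sigma_i\sqrt m)$. Also $\mathbb E_Q|\psi|^2\le r+1$.

Let $\mathcal F$ consist of the functions $g(T)=M\psi(T)/|M\psi(T)|$, where $M$ is a $K\times K$ matrix of grid numbers and $0/0=0$. Put $\Gamma_g=\mathbb E_Q[\psi g^\top]$.

> **Algorithm 2.** Compute $(T_t,u_t)$ for the points of $S_2$.
>
> 1. (Reweighting) Find $\omega\in[0,1]^n$ with $\sum_t(1-\omega_t)\le2\beta n$ and $\hat\Sigma(\omega)\preceq(1+\delta')I$.
> 2. (Second projection) For $g\in\mathcal F$, form $\hat C_g=n^{-1}\sum_t\omega_tu_tg(T_t)^\top\in\mathbb R^{m\times K}$.
> 3. (Second thresholding) Find $\hat B$ with $\rho(\hat B)\le\beta$ and $\|\hat C_g-\hat B\Gamma_g\|_*\le\lambda$ for all $g\in\mathcal F$.
>
> Return $P_{\hat B}$. Abort if either convex program is infeasible.

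## 4 Theoretical Analysis

**Theorem 1 (Upper bound).** *Let $d\le n$. For every distribution $P$ on $\mathbb R^d$, MixDPT with the selection rule of Section 5 runs in time $n^{O(K^2)}$. With probability at least $1-C/n$, it returns $\hat P\in\mathcal G_{k,r}$ such that*
$$\mathrm{TV}(\hat P,P)\le C\,k^{3/2}(r+1)^{11/2}(\log n)^2\Big(\eta+\sqrt{d/n}\Big).\tag{1}$$

**Remark 2.** Both terms in (1) are necessary. No element of $\mathcal G_{k,r}$ is closer to $P$ than $\eta$, and the term $\sqrt{d/n}$ is needed already for spherical mixtures (Acharya et al., 2014). For $r=0$ the sample size is $\tilde O(k^3d/\epsilon^2)$, which closes the gap between $\epsilon^{-4}$ and $\epsilon^{-2}$ left in that paper.

We do not claim that the powers of $k$, $r$ and $\log n$ are optimal, and the running time is polynomial only for fixed $k$ and $r$. Our observations are independent, whereas Diakonikolas et al. (2016) and Liu and Moitra (2022) allow an adversary who sees the sample.

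**Remark 3 (Proof sketch, and the role of the second projection).** The first round leaves a missed signal $B$ with $\rho(B)\le\beta$. Stopping there would guarantee only an error of order $\sqrt\beta$, which is the old rate. By Lemma 3, however, the density of $P_B$ relative to $Q$ is $1+\langle B\psi(T),u\rangle$ up to an error of order $\rho(B)$. It therefore suffices to estimate the function $B\psi$ in $L^1$, even though $B$ itself may be unidentifiable. The second projection does this.

Next we consider the Hellinger distance. We use the partite bipartite planted clique conjecture of Brennan and Bresler (2020), in the following form.

**Conjecture 1.** *Let $N$ and $d$ be polynomially related, let $s=o(\sqrt N)$ divide $N$, and let $q=o(\sqrt d)$. The rows of an $N\times d$ matrix of fair bits are split into $s$ known groups of equal size. Under the alternative, one uniformly random row from each group and $q$ uniformly random columns are chosen, and the entries where they meet are set to one. Then no randomized polynomial-time test has total error at most $1/2$ for all large sizes.*

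**Theorem 2 (Computational lower bound: Hellinger distance).** *Assume Conjecture 1. Fix $a>0$ and a sequence $d=d_n$ with $n^a\le d\le n$. Consider polynomial-time estimators that output a density which can be evaluated in polynomial time. No such estimator, given $n$ observations, satisfies*
$$H^2(\hat P,P)\le c\,\frac{\sqrt{d/n}}{(\log n)^4}$$
*with probability at least $0.9$, for all large $n$ and all three-component mixtures $P$ with identity covariances and $\max_i|\mu_i|^2\le64\log n$.*

The class in Theorem 2 has a Hellinger $1/n$-net of size $n^{O(d)}$, so its minimax squared Hellinger risk is $O(d\log n/n)$ (Birgé, 1983). Since $H^2\le2\,\mathrm{TV}$, the two theorems determine both polynomial-time rates over $\mathcal G_{k,r}$ for fixed $k\ge3$ and $r$, up to logarithms and under Conjecture 1. The rate is $\sqrt{d/n}$ in total variation and $(d/n)^{1/4}$ in Hellinger distance. In particular, the bounded-radius assumption of He and Cheng (2026) cannot be dropped.

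## 5 Data-driven Hyperparameter Selection

We run Steps 1–4 for every choice of $\varepsilon$, $\nu$, seeds and anchor, and collect the outputs $P_1,\dots,P_N$. If there are none, we return $N(0,I_d)$. There are $n^{O(K)}$ choices of seeds, and an anchor is described by $O(K^2)$ grid numbers. Hence $N$ and $|\mathcal F|$ are both $n^{O(K^2)}$.

Let $\mathcal A$ consist of the sets $\{p_j>p_l\}$, and let $\mathbb P_n$ be the empirical measure of $S_3$. We return the candidate that minimizes $\max_{A\in\mathcal A}|P_j(A)-\mathbb P_n(A)|$. By Devroye and Lugosi (2001, Theorem 6.3), its error is at most $3\min_j\mathrm{TV}(P_j,P)+2\max_{A\in\mathcal A}|\mathbb P_n(A)-P(A)|$. Hoeffding's inequality then gives, with probability at least $1-C/n$,
$$\mathrm{TV}(\hat P,P)\le3\min_j\mathrm{TV}(P_j,P)+CK\sqrt{\log n/n}.\tag{2}$$

The quantities $\Gamma_g$ and $P_j(A)$ are computed by Monte Carlo with $n^{O(K^2)}$ draws. By Chebyshev's inequality, all of them are accurate to $n^{-2}$ with probability $1-1/n$, in Frobenius norm for $\Gamma_g$. The convex programs are solved to accuracy $n^{-C}$ by the ellipsoid method. Since $\rho(B)\le1$ implies $\|B\|_F\le\sqrt n$, these approximations change the bounds below by $O(1/n)$, and we suppress them. The total time is $n^{O(K^2)}$.

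## 6 Proofs

### 6.1 Proof of Theorem 1

We may assume that the right side of (1) is below one. Then $n$ is large, $K\le n$, and $\delta,\beta,\lambda$ are small. "With high probability" means with probability at least $1-C/n$.

Fix $P^*\in\mathcal G_{k,r}$ with $\mathrm{TV}(P,P^*)\le\eta+1/n$. Choose $\varepsilon$ so that
$$\mathrm{TV}(P,P^*)+\sqrt{d/n}\le\varepsilon\le3\big(\eta+\sqrt{d/n}\big).$$
Call component $i$ of $P^*$ *heavy* if $w_i\ge w_0$. The other components have total weight at most $kw_0\le\beta/4$. By (2), it suffices to exhibit one candidate within $C\lambda$ of $P$.

**Step 1 (Good seeds exist).** Consider independent draws $X_j=F\zeta_j+\sigma Z_j$, $0\le j\le r+1$, from one component. Put $\Xi=[\zeta_0,\dots,\zeta_r]$ and $\mathbf Z=[Z_0,\dots,Z_r]$, so that $\mathbf X=F\Xi+\sigma\mathbf Z$. Call the tuple *regular* if
$$\|\Xi^{-1}\|_F^2\le C(r+1)^3,\quad \sum_j|\zeta_j|^2\le C(r+1)^2,\quad \sum_j|Z_j|^2\le C(r+1)d,\quad \ell\ge\sigma/C.$$

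A tuple is regular with probability at least $0.9$. For the first bound, $\|\Xi^{-1}\|_F^2$ is the sum of the inverse squared distances from each row of $\Xi$ to the span of the others. For a Gaussian row this distance is distributed as $|N(0,1)|$. For the row of ones it is $\sqrt{r+1}$ times the absolute value of a coordinate of a uniform unit vector. Each is below $t$ with probability at most $Ct$, and we take $t=c/(r+1)$. The next two bounds follow from Markov's inequality. The last follows by projecting $Z_{r+1}$ on a direction normal to the affine hull, which exists because $r<d$.

The entries of $\alpha=\Xi^{-1}\zeta_{r+1}$ sum to one, and $X_{r+1}-\mathbf X\alpha=\sigma(Z_{r+1}-\mathbf Z\alpha)$. So a regular tuple also has $\ell\le n^C\sigma$.

Couple $S_0$ with a sample from $P^*$. With high probability the two differ in at most $2\varepsilon n$ places. With high probability, too, each heavy component supplies at least $8\varepsilon n$ disjoint tuples of the coupled sample, at least half of them regular. Hence $S_0$ contains a regular tuple from every heavy component. Take these as seeds, with $k'$ the number of heavy components, and label these components $1,\dots,k'$.

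Put $B_i^0=\Pi_{V_0}^\perp F_i/\sigma_i$ for all $i\le k$. For heavy $i$, the columns of $\mathbf X_i$ lie in $V_0$, so $B_i^0=-\Pi_{V_0}^\perp\mathbf Z_i\Xi_i^{-1}$ and
$$\|B_i^0\|_F^2\le C(r+1)^4d.\tag{3}$$
If $d<16K$, go directly to Step 4.

**Step 2 (Algorithm 1 removes little clean weight).** Condition on $S_0$ and the seeds. Under $P^*$, the vector $u_{V_0}(X)$ has the form in Lemma 2, with $b=B_i^0\zeta$ and $i$ the random label. Let $E$ be the span of the columns of all the $B_i^0$, so $\dim E\le K$. By Lemma 1, the second moment matrix equals $\bar\nu I$ on $E^\perp$.

Choose $\nu$ within $1/n$ of $\bar\nu$, and apply Lemma 2 with $\alpha=\varepsilon$ and $E'=E^\perp$. With high probability there is a set $G$ of indices, with $|G^c|\le2\varepsilon n$, such that for unit vectors $v$,
$$\frac1n\sum_{t\in G}\langle v,u_t\rangle^2\le\nu+\delta\qquad\text{if }v\perp E,\tag{4}$$
$$\frac1n\sum_{t\in G}\omega_t\langle v,u_t\rangle^2\ge\nu-\delta+\gamma(v)\qquad\text{if }\sum_{t\in G}(1-\omega_t)\le5\varepsilon n.\tag{5}$$

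We claim that Algorithm 1 maintains
$$\sum_{t\in G}(1-\omega_t)\le\sum_{t\notin G}(1-\omega_t).\tag{6}$$
Suppose (6) holds before a pass. Both sides are at most $2\varepsilon n$, so $J$ exists. Its weight is at most $2\varepsilon n+1\le3\varepsilon n$. Thus (5) applies to the weights $\omega_t1\{t\notin J\}$.

Choose an orthonormal basis $e_1,\dots,e_{6K}$ of $\mathbb R^{6K}$ such that $v_j=U\Lambda^{-1/2}e_j$ is orthogonal to $E$ for all $j>K$. Then
$$\tau_t=\sum_j\langle v_j,u_t\rangle^2,\qquad v_j^\top\hat\Sigma(\omega)v_j=1+\nu|v_j|^2,\qquad \delta|v_j|^2\le0.1.$$
For a set $S$ of indices, write $m_j(S)=n^{-1}\sum_{t\in S}\omega_t\langle v_j,u_t\rangle^2$. By (5), $m_j(G\setminus J)\ge(\nu-\delta)|v_j|^2$ for all $j$. It follows that:

- for $j\le K$, $\ m_j(G\cap J)\le1+\delta|v_j|^2\le1.1$;
- for $j>K$, by (4), $\ m_j(G\cap J)\le2\delta|v_j|^2\le0.2$ and $m_j(G^c)\ge1-\delta|v_j|^2\ge0.9$.

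The set $J$ carries the largest scores and at least as much weight as $G^c$. Therefore
$$\sum_{t\in J}\omega_t\tau_t\ge\sum_{t\notin G}\omega_t\tau_t\ge4.5Kn,\qquad \sum_{t\in G\cap J}\omega_t\tau_t\le2.1Kn.$$
The pass removes weight proportional to $\omega_t\tau_t$ on $J$. Less than half of it comes from $G$, so (6) is preserved.

**Step 3 (The missed signal is small).** When the algorithm stops, $v^\top\hat\Sigma(\omega)v\le\nu+10\delta$ for every unit $v\perp V$. By (5) and (6), $\gamma(v)\le11\delta$ for such $v$.

Let $i$ be heavy. The variable $\langle v,B_i^0\zeta\rangle$ is Gaussian, possibly degenerate, with second moment $|B_i^{0\top}v|^2$. So its absolute value is at least $|B_i^{0\top}v|/10$ with probability at least $0.8$. Also $|B_i^0\zeta|^2\le10\|B_i^0\|_F^2$ with probability at least $0.9$. By (3) and the definition of $\gamma$,
$$c\,w_i\min\big\{|B_i^{0\top}v|^2/(r+1)^4,\ 1\big\}\le\gamma(v)\le11\delta.$$
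Since $w_i\ge w_0$ and $C_3$ is large, the minimum is attained by its first term. This bounds the operator norm of $\Pi_V^\perp B_i^0$, a matrix with $r+1$ columns. Hence
$$w_i\|\Pi_V^\perp F_i/\sigma_i\|_F^2\le C(r+1)^5\delta\qquad\text{for all heavy }i.\tag{7}$$

**Step 4 (A good anchor exists).** Fix a heavy component and drop its index. Make the following choices:

- $\tilde\sigma$ is the allowed value nearest to $\sigma$;
- $\tilde\Xi$ is a rounding of $\Xi$ to the grid;
- $\tilde{\mathbf Z}$ is a rounding of $(\sigma/\tilde\sigma)\Pi_V\mathbf Z$ to the grid.

Put $R=\Xi\tilde\Xi^{-1}$. Both $\Xi$ and $\tilde\Xi$ have first row $(1,\dots,1)$, so $R$ has first row $(1,0,\dots,0)$. Moreover $FR=(\mathbf X-\sigma\mathbf Z)\tilde\Xi^{-1}$. By regularity,
$$|\tilde\sigma/\sigma-1|+\|R-I\|_F+\|A-\Pi_VFR\|_F/\sigma\le n^Ch.$$

Define $B^\circ=\Pi_V^\perp FR/\tilde\sigma$ and $\tilde F=A+\tilde\sigma B^\circ$. We pass from $F\zeta+\sigma Z$ to $\tilde F\zeta+\tilde\sigma Z$ by three replacements.

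1. Replacing $\zeta$ by $R\zeta$ costs at most $C\|R-I\|_F$ in total variation.
2. Replacing $FR$ by $\tilde F$ costs at most $\|\tilde F-FR\|_F/\sigma$, as one sees by conditioning on $\zeta$.
3. Replacing $\sigma$ by $\tilde\sigma$ costs at most $C\sqrt d\,|\tilde\sigma/\sigma-1|$.

For $C_7$ large, the sum is at most $1/n$.

Renormalize the heavy weights and round them to the grid, so that $1/n\le\tilde w_i\le3w_i$. Let $B^\circ$ now denote the matrix formed by all the blocks. By (7) and the choice of $C_4$,
$$\rho(B^\circ)\le\beta,\qquad \mathrm{TV}(P,P_{B^\circ})\le\varepsilon+kw_0+C/n\le\beta.\tag{8}$$
If $d<16K$, then $P_{B^\circ}=Q$ is a candidate and the proof is complete.

**Step 5 (The second projection is accurate).** Condition on $S_0$, $S_1$ and the choices made so far. By (8), we can couple $S_2$ with a sample $(T_t^\circ,u_t^\circ)$ from $P_{B^\circ}$, each pair disagreeing with probability at most $\beta$.

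Here $b=B_i^\circ\zeta$ satisfies $\mathbb E|b|^2\le\beta$. By Lemma 1, $\mathbb Eu^\circ u^{\circ\top}\preceq(1+\beta)I$ and $\bar\nu\ge1-\beta$. Apply Lemma 2 with $\alpha=\beta$ and $E'=\mathbb R^m$. With high probability, the set $G$ where the samples agree has $|G^c|\le2\beta n$, and
$$\frac1n\sum_tu_t^\circ u_t^{\circ\top}\preceq(1+\delta')I,\qquad \frac1n\sum_{t\in G}\omega_tu_tu_t^\top\succeq(1-\delta')I\tag{9}$$
for all $\omega$ with $\sum_t(1-\omega_t)\le2\beta n$. In particular, $\omega=1_G$ is feasible in Algorithm 2.

Let $\omega$ be any feasible point, and put $C_g^\circ=n^{-1}\sum_tu_t^\circ g(T_t^\circ)^\top$. Then
$$\hat C_g-C_g^\circ=\frac1n\sum_{t\notin G}\omega_tu_tg(T_t)^\top-\frac1n\sum_t\big(1-\omega_t1_G(t)\big)u_t^\circ g(T_t^\circ)^\top.$$
In each sum the weights add up to at most $4\beta n$. By (9) and feasibility, the corresponding weighted second moment matrix, normalized by $n$, is at most $2\delta'I$.

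Let $U\in\mathbb R^{m\times K}$ satisfy $\|U\|\le1$. Since $|g|\le1$, we have $|\langle Ug,u\rangle|\le|U^\top u|$. By Cauchy–Schwarz, each of the two normalized sums has inner product at most $\sqrt{4\beta\cdot2K\delta'}$ with $U$. By duality,
$$\|\hat C_g-C_g^\circ\|_*\le C\sqrt{K\beta\delta'}.\tag{10}$$

The summands $u_t^\circ g(T_t^\circ)^\top$ are independent and have Frobenius norm at most $\sqrt m$. So $\mathbb E\|C_g^\circ-\mathbb EC_g^\circ\|_F\le\sqrt{m/n}$. The bounded differences inequality and a union bound over $\mathcal F$ give, with high probability,
$$\max_{g\in\mathcal F}\|C_g^\circ-\mathbb EC_g^\circ\|_*\le\sqrt K\cdot CK\sqrt{dL/n}\le C\sqrt{KL}\,\beta.\tag{11}$$

Finally, apply Lemma 3 to $f=\langle Ug(T),u\rangle$. Under $Q$, the vector $u$ is independent of $T$, with mean zero and covariance $I$. Thus $\mathbb E_Q[(1+\langle B^\circ\psi,u\rangle)f]=\langle U,B^\circ\Gamma_g\rangle$, and
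$$\|\mathbb EC_g^\circ-B^\circ\Gamma_g\|_*\le C\beta.\tag{12}$$
By (8) and (10)–(12), $B^\circ$ is feasible for the second thresholding once $C_6$ is large.

**Step 6 (Every feasible point is a good estimate).** Let $\hat B$ be feasible and put $D=\hat B-B^\circ$. Then $\|D\Gamma_g\|_*\le2\lambda$ for all $g\in\mathcal F$, and $\|D\|_F\le2\sqrt n$.

Write $D=UM$, where $U\in\mathbb R^{m\times K}$ has orthonormal columns. Let $M'$ be a rounding of $M$ to the grid, and let $g\in\mathcal F$ be the corresponding function. Pointwise,
$$\langle M\psi,g\rangle\ge|M'\psi|-Kh|\psi|\ge|M\psi|-2Kh|\psi|.$$
Since $|D\psi|=|M\psi|$ and $\mathbb E_Q\langle M\psi,g\rangle=\langle U,D\Gamma_g\rangle$, we obtain
$$\mathbb E_Q|D\psi|\le\|D\Gamma_g\|_*+2Kh\sqrt{r+1}\le3\lambda.$$

Apply Lemma 3 to $\hat B$ and to $B^\circ$, with an arbitrary $f$ bounded by one. Under $Q$ we have $\mathbb E|\langle v,u\rangle|\le|v|$ for each fixed $v$, so
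$$\mathrm{TV}(P_{\hat B},P_{B^\circ})\le C\beta+\tfrac12\mathbb E_Q|D\psi|\le C\lambda.$$
Together with (8) and (2), this gives $\mathrm{TV}(\hat P,P)\le C\lambda$, which is (1). $\square$

### 6.2 Proof of Theorem 2

The first two steps follow known reductions: Gaussianization as in Ma and Wu (2015), and block rotations as in Brennan and Bresler (2020). The third turns a density estimate into a test.

Put $q=\lfloor\sqrt d/\log n\rfloor$, $s=\lfloor\sqrt n/\log n\rfloor$ and $\mu=c_0/\sqrt{\log n}$, with $c_0$ small. Let $\ell$ be the power of two such that $32\log n\le\mu^2q/\ell<64\log n$. Let $N$ be the least multiple of $s\ell$ that is at least $400n$. Then $N\asymp n$, and
$$w:=s\ell/N\asymp\sqrt{d/n}\,/(\log n)^4.$$
Take an instance of the problem in Conjecture 1 with these parameters.

**Step 1 (Gaussianization).** Let $\phi_\mu$ be the $N(\mu,1)$ density. Let $f_1$ be $\phi_\mu$ conditioned on the set $\{\phi_\mu\le1.5\phi_0\}$. For small $c_0$, the excluded set has $\phi_\mu$-probability at most $n^{-3}$. So $f_0=2\phi_0-f_1$ is a density.

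Replace each one in the matrix by a draw from $f_1$, and each zero by a draw from $f_0$. Fair bits become exactly standard Gaussian. The planted entries become independent $N(\mu,1)$ variables, up to total variation $o(1)$ overall.

**Step 2 (Rotation).** Split each group into blocks of $\ell$ rows, and multiply each block by an orthogonal Hadamard matrix. Multiply every row by an independent random sign. Then draw $2n$ rows without replacement.

Under the null, these rows are independent $N(0,I_d)$ vectors. Under the alternative, let $\theta$ equal $\mu/\sqrt\ell$ on the planted columns and zero elsewhere, so that $32\log n\le|\theta|^2<64\log n$. Each block contains at most one planted row, so exactly $s\ell$ of the $N$ rows have mean $\pm\theta$.

Drawing $j$ balls with or without replacement from an urn of $N$ balls of two types gives laws within total variation $2j/N$ (Diaconis and Freedman, 1980, Theorem 4). Hence, given $\theta$, the rows are within $0.01+o(1)$ of an independent sample from
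$$P=(1-w)N(0,I)+\tfrac w2N(\theta,I)+\tfrac w2N(-\theta,I).$$

**Step 3 (The test).** Compute $\hat P$ from the first $n$ rows. Let $\Phi=N(0,I_d)$, with density $\phi$, and put $A=\{\hat p>100n\phi\}$. Reject if one of the other $n$ rows lies in $A$. Since $\Phi(A)\le1/(100n)$, the type I error is at most $0.01$.

Under the alternative, suppose that $H^2(\hat P,P)\le w/10$. Let $A'=\{x:|\langle\theta,x\rangle|\ge|\theta|^2/2\}$. Then $\Phi(A')\le2n^{-4}$ and $P(A')\ge w/2$. By the definition of $A$, we have $\hat P(A'\setminus A)\le200n^{-3}$. Since $p\le2(\sqrt p-\sqrt{\hat p})^2+2\hat p$,
$$P(A'\setminus A)\le2H^2(\hat P,P)+400n^{-3}\le w/4.$$
So $P(A)\ge w/4$. As $nw\to\infty$, the test rejects with probability $1-o(1)$.

An estimator as in Theorem 2, with $c$ small, would therefore give total error at most $0.12+o(1)$. This contradicts Conjecture 1. $\square$

## Appendix: Technical Lemmas

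**Lemma 1 (Normalized Gaussian vectors).** *Let $m\le n$, $b\in\mathbb R^m$, $Z\sim N(0,I_m)$ and $u=\sqrt m(b+Z)/|b+Z|$. Then $\mathbb Euu^\top=\nu(b)I+\kappa(b)bb^\top$, where*
$$1-|b|^2/m\le\nu(b)\le1,\qquad \frac1{5(1+|b|^2/m)}\le\kappa(b)\le1.$$
*For a unit vector $v$, put $s^2(v,b)=\langle v,b\rangle^2/(1+|b|^2/m)$. Then*
$$\mathbb E\min\{\langle v,u\rangle^2,L\}\ge\nu(b)+\tfrac15\min\{s^2(v,b),1\}-1/n.$$

*Proof.* Let $y=b+Z$. Completing the square gives
$$\mathbb E\big[yy^\top e^{-t|y|^2}\big]=(1+2t)^{-m/2}e^{-t|b|^2/(1+2t)}\Big(\frac{I}{1+2t}+\frac{bb^\top}{(1+2t)^2}\Big).$$
Integrate over $t>0$ and multiply by $m$. This gives the stated form, with
$$\frac m{m+4+|b|^2}=m\int_0^\infty e^{-t(m+4+|b|^2)}dt\le\kappa(b)\le m\int_0^\infty(1+2t)^{-m/2-2}dt\le1.$$
Taking traces gives $\nu(b)=1-\kappa(b)|b|^2/m$, and the first claim follows.

For the second claim, write $s=s(v,b)\ge 0$. Suppose first that $s^2\ge128$. With probability above $1/2$, we have both $|y|^2\le8(m+|b|^2)$ and $|\langle v,Z\rangle|\le2$. On that event $\langle v,u\rangle^2\ge s^2/32\ge4$. So the expectation is at least $2\ge\nu(b)+1$.

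Now suppose that $s^2<128$. By the first claim, it suffices to show that truncation at $L$ costs at most $1/n$. It costs nothing if $m\le L$, so let $m>L$. The noncentral $\chi^2$ bound of Birgé (2001, Lemma 8.1) states that
$$\mathbb P\Big(|y|^2\le m+|b|^2-2\sqrt{(m+2|b|^2)x}\Big)\le e^{-x}.$$
Taking $x=m/16$ shows that $|y|^2\ge(m+|b|^2)/4$ outside an event of probability $e^{-m/16}$. When this holds, $|\langle v,u\rangle|\le2s+2|\langle v,Z\rangle|$. Thus $\mathbb P(\langle v,u\rangle^2>L)\le n^{-2}$ for large $C_1$. Since $\langle v,u\rangle^2\le m\le n$, the cost is at most $1/n$. $\square$

**Lemma 2 (Stability of second moments).** *Let $m\le d\le n$. Let $u^\circ$ be as in Lemma 1, with $b$ random and independent of $Z$. Put*
$$\Sigma=\mathbb Eu^\circ u^{\circ\top},\qquad\bar\nu=\mathbb E\nu(b),\qquad\gamma(v)=\tfrac15\mathbb E\min\{s^2(v,b),1\}.$$
*Let $E'$ be a fixed subspace on which $\Sigma\preceq2I$. Let $(u_t,u_t^\circ)$, $t\le n$, be independent pairs with $u_t^\circ$ distributed as $u^\circ$. Suppose $u_t=u_t^\circ$ for $t\in G$, where the events $\{t\notin G\}$ are independent and have probability at most $\alpha$, with $\alpha\ge\sqrt{d/n}$. Put $\Delta=C(L\alpha+L^{3/2}\sqrt{d/n})$.*

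*Then, with probability at least $1-C/n$, we have $|G^c|\le2\alpha n$ and:*

*(a) $n^{-1}\sum_t\langle v,u_t^\circ\rangle^2\le v^\top\Sigma v+\Delta$ for all unit $v\in E'$;*

*(b) $n^{-1}\sum_{t\in G}\omega_t\langle v,u_t\rangle^2\ge\bar\nu+\gamma(v)-\Delta$ for all unit $v$ and all $\omega\in[0,1]^n$ with $\sum_{t\in G}(1-\omega_t)\le5\alpha n$.*

*Proof.* The bound on $|G^c|$ follows from Chernoff's inequality, since $\alpha n\ge\sqrt n$.

Part (a) is the matrix Bernstein inequality. The compressions of $u_t^\circ u_t^{\circ\top}$ to $E'$ have norm at most $m$, and their squares have expectation at most $2mI$. So the deviation is at most $C\sqrt{m\log n/n}+Cm\log n/n$.

For (b), the function $z\mapsto\min\{z^2,L\}$ is bounded by $L$ and is $2\sqrt L$-Lipschitz. By symmetrization and contraction,
$$\mathbb E\sup_{|v|=1}\Big|\frac1n\sum_t\min\{\langle v,u_t^\circ\rangle^2,L\}-\mathbb E\min\{\langle v,u^\circ\rangle^2,L\}\Big|\le8\sqrt{Lm/n}.$$
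By bounded differences, the supremum exceeds its mean by at most $CL\sqrt{\log n/n}$ with probability $1-1/n$. Deleting $G^c$ and inserting the weights lowers the truncated average by at most $7L\alpha$. Lemma 1 completes the proof. $\square$

**Lemma 3 (Linearization).** *In the notation of Section 3, let $f(T,u)$ satisfy $\mathbb E_Q[e^{|f|}\mid T]\le4$ for every value of $T$. Then for every $B$,*
$$\Big|\mathbb E_{P_B}f-\mathbb E_Q\big[(1+\langle B\psi(T),u\rangle)f\big]\Big|\le C\rho(B).$$
*The condition holds if $|f|\le1$, and also if $f=\langle v(T),u\rangle$ with $|v(T)|\le1$.*

*Proof.* The triple $(i,\zeta,x)$ has the same law under $P_B$ and $Q$, and we condition on it. Then $z=y/\tilde\sigma_i$ is $N(b,I)$ under $P_B$, with $b=B_i\zeta$, and is $N(0,I)$ under $Q$. Write $\mathbb E_b$ and $\mathbb E_0$ for these two conditional expectations. Under $\mathbb E_0$, the direction $u$ is uniform given $|y|$. Hence $\mathbb E_0e^{|f|}\le4$ and $\mathbb E_0f^2\le8$. We claim that
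$$\big|\mathbb E_bf-\mathbb E_0[(1+\langle b,z\rangle)f]\big|\le C|b|^2.\tag{13}$$

If $|b|\le1$, this follows from Cauchy–Schwarz, because
$$\mathbb E_0\big(e^{\langle b,z\rangle-|b|^2/2}-1-\langle b,z\rangle\big)^2=e^{|b|^2}-1-|b|^2\le|b|^4.$$
If $|b|>1$, the variational formula for relative entropy gives $\mathbb E_b|f|\le|b|^2/2+\log4$. The other term in (13) is at most $\sqrt{8(1+|b|^2)}$ in absolute value. This proves (13).

Now average over $(i,\zeta,x)$, using $\mathbb E|b|^2=\rho(B)$ and $\langle b,z\rangle=\langle B\chi,u\rangle$. Under $Q$, the vector $u$ is independent of $(\chi,T)$, so $\chi$ may be replaced by $\psi(T)$. This gives the inequality.

For the last assertion, bounded $f$ is immediate. Under $Q$, the even moments of $\langle v,u\rangle$ are at most those of $N(0,|v|^2)$. Therefore $\mathbb E_Qe^{|\langle v,u\rangle|}\le2e^{1/2}<4$ when $|v|\le1$. $\square$
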